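\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\tH}{\tilde H}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\cd}{\widetilde{\mathrm{cd}}}
\newcommand{\cpct}{\mathrm{c}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
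\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[On the size of Emerton's spaces]{On the size of Emerton's $p$-adic Banach spaces for $\SL_{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calegari and Emerton conjectured that completed homology vanishes above a certain degree $q_{0}$, and has codimension $l_{0}$ in that degree. We prove the non-vanishing half of this prediction for $\SL_{n}$ over every totally real or CM field, for all but finitely many $p$: at a suitable tame level, the codimension is at most $l_{0}$ in some degree $\ge q_{0}$. For $\SL_{n}(\Z)$ and $p\equiv\pm3 \bmod 8$, no tame level is needed. This gives lower bounds of the conjectured order for the growth of mod $p$ cohomology, and corresponding bounds for torsion. The method is to bound the codimension by the $2$-adic valuation of a Lefschetz number.
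\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statements of Results}

\subsection{The expected size of completed cohomology}

Let $F$ be a totally real field or a CM field, let $n\ge 2$, and let $\bG$ be $\SL_{n}/F$, viewed as a group over $\Q$. We write $D=(n^{2}-1)[F:\Q]$ for its dimension and $d$ for the dimension of its symmetric space $X$. Fix an odd prime $p$ and an integer $N$ prime to $p$. The principal congruence subgroups $\Gamma(Np^{r})\subset\SL_{n}(\cO_{F})$ give rise to Emerton's Banach spaces \cite{emerton}:
$$
	\tH^{j}(N)
	=
	\Big(\varprojlim_{s}\varinjlim_{r}H^{j}(\Gamma(Np^{r}),\Z/p^{s})\Big)\otimes\Q_{p}.
$$
We shall work with their continuous duals
$$
	\tH_{j}(N)
	=
	\Big(\varprojlim_{r}H_{j}(\Gamma(Np^{r}),\Z_{p})\Big)\otimes\Q_{p},
$$
and with the duals $\tH_{j}^{\BM}(N)$ of the compactly supported spaces. These are finitely generated modules over $\Lambda=\Z_{p}[[G]][1/p]$, where $G$ is the principal congruence subgroup of level $p$ in $\SL_{n}(\cO_{F}\otimes\Z_{p})$. The size of such a module is measured by its codimension, and a large module has small codimension. We put
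$$
	c(N)=\min_{j}\,\codim\tH_{j}(N).
$$

Hill \cite{hill} introduced the largest degree $\cd(\bG,\Q_{p})$ in which Emerton's space is non-zero at some tame level, and its compactly supported analogue $\cd_{\cpct}(\bG,\Q_{p})$. He bounded both numbers by $d-\rank_{\Q}\bG$, and conjectured the bound $d-\rank_{\R}\bG$. Calegari and Emerton later proposed the exact answer (see \cite{ce-survey}, or Conjecture 1.3 of \cite{hansen-johansson}). Let $l_{0}$ be the difference between the absolute ranks of $\bG(\R)$ and of its maximal compact subgroup, and let $q_{0}=(d-l_{0})/2$. If $F$ has $g$ infinite places, then
$$
	(l_{0},q_{0})
	=
	\begin{cases}
		\big(g\lfloor\frac{n-1}{2}\rfloor,\ g\lfloor\frac{n^{2}}{4}\rfloor\big) & \hbox{if $F$ is totally real,}\\[2pt]
		\big(g(n-1),\ g\frac{n(n-1)}{2}\big) & \hbox{if $F$ is CM.}
	\end{cases}
$$
Their conjecture asserts, in particular, that
\begin{equation}
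	\label{conjecture}
	\tH_{j}(N)=\tH^{\BM}_{j}(N)=0\ \hbox{ for } j>q_{0},
	\qquad
	\codim\tH_{q_{0}}(N)=l_{0}.
\end{equation}
Thus it predicts both an upper bound and a lower bound on the size of these spaces. The lower bound is the subject of this paper. It expresses the expectation that there are enough $p$-adic automorphic forms to account for all odd Galois representations, including those which are not self-dual.

The conjecture is made for all reductive groups. For semi-simple groups with $l_{0}=0$, the lower bound follows from limit multiplicity formulae \cite{ce-annals}. Upper bounds are known for many Shimura varieties \cite{scholze,hansen-johansson}, and a few groups of small rank can be treated by hand (see the introduction to \cite{hansen-johansson}). When $l_{0}>0$ the Euler characteristics vanish, and classical automorphic forms are expected to be too scarce to fill the space. A lower bound would follow from the conjecture of Calegari and Geraghty on the vanishing of mod $p$ cohomology at finite level, which is taken as a hypothesis by Gee and Newton \cite{gee-newton}.

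Unconditional lower bounds for cohomology growth have been obtained from automorphisms of finite order, through Lefschetz numbers or Smith theory; see Rohlfs \cite{rohlfs} and Kionke \cite{kionke-lefschetz,kionke-towers}. The exponent of growth found in this way is essentially the dimension of the fixed subgroup. For $\SL_{n}(\Z)$ this is about $n^{2}/2$, whereas (\ref{conjecture}) predicts about $n^{2}-n/2$.

\subsection{Results and plan of the paper}

Our main result (Theorem \ref{main}) is the conjectured lower bound, in each of the following situations:
\begin{itemize}
	\item[(A)]
	$F=\Q$, $n\ge3$, $p\equiv\pm3\bmod 8$, and $N$ is any integer prime to $p$;
	\item[(B)]
	$F$ is any totally real or CM field, $p>2n+3$ is unramified in $F$, and $N$ is a multiple of a certain integer $N_{0}(F,n,p)$ prime to $p$.
\end{itemize}
We prove that in these cases
$$
	\codim\tH_{j}(N)\le l_{0}
	\quad\hbox{for some } j\ge q_{0}.
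$$
In particular $\cd(\bG,\Q_{p})$ and $\cd_{\cpct}(\bG,\Q_{p})$ are at least $q_{0}$. We deduce (Corollary \ref{growth}) that
$$
	\dim H^{\bullet}(\Gamma(Np^{r}),\F_{p})\gg p^{r(D-l_{0})},
$$
and that for a coefficient system which is not conjugate self-dual, the same bound holds for the number of generators of the torsion in cohomology. For example, if $n\ge 3$ and $\Gamma(3^{r})\subset\SL_{n}(\Z)$, then the $3$-torsion in $H^{\bullet}(\Gamma(3^{r}),\Z^{n})$ has rank $\gg 3^{r(n^{2}-1-\lfloor(n-1)/2\rfloor)}$.

We do not prove the vanishing predicted by Hill or by Calegari and Emerton, and so we do not show that $j=q_{0}$. It does follow (Corollary \ref{implication}) that in cases (A) and (B), the first assertion of (\ref{conjecture}) implies the second.

The proof uses the Lefschetz number of an involution, but it is the $2$-adic valuation of this number which matters, and not its size. In \S\ref{algebrasec} we show (Theorem \ref{divisibility}) that the Lefschetz number of an Iwasawa module of codimension $c$ is divisible by $2^{c}$. The argument adapts the device, due to Avramov and Buchweitz \cite{avramov-buchweitz}, of evaluating a Hilbert series at $-1$; a related use of an involution appears in Walker's work \cite{walker} on total Betti numbers. In \S\ref{congruencesec} we apply this to congruence subgroups, and gain a further factor of $2$ from Poincar\'e duality. The boundary is controlled by Hill's calculation for nil-manifolds.

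It remains to find Lefschetz numbers with small $2$-adic valuation. In \S\ref{levelonesec} we settle case (A) using classical mass formulae. For case (B), the starting point is that each self-dual cusp form contributes $2^{l_{0}}$ times an integer (compare \cite{bls}). We therefore need a Hecke-stable summand in which these integers have odd sum. In \S\ref{galoissec} we isolate a single cusp form, Steinberg at $p$, by Ramakrishna's method \cite{ramakrishna}. We follow Patrikis \cite{patrikis} in applying that method to a symmetric power, and Khare \cite{khare} in exploiting the uniqueness of the resulting lift. The proofs of the main results are completed in \S\ref{mainsec}.

\section{Involutions on Iwasawa Modules}
\label{algebrasec}

\subsection{Some facts about codimension}

In this section $G$ is any uniform pro-$p$ group of dimension $D$, with $p$ odd. Let $E/\Q_{p}$ be a finite extension with valuation ring $\cO$, uniformizer $\varpi$ and residue field $k$. We write
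$$
	\Lambda=\cO[[G]][1/p],
	\qquad
	\Omega=k[[G]].
$$
Modules are finitely generated throughout. The graded ring of $\Omega$ for the powers of its maximal ideal $I$ is a polynomial ring $S=k[x_{1},\ldots,x_{D}]$ (Theorem 7.24 of \cite{ddms}).

For a module $M$ over $\Lambda$ or $\Omega$, we write $\Ext^{i}(M)$ for the extension groups with values in the ring. These are made into left modules by $g\mapsto g^{-1}$. The \emph{codimension} of $M$ is the least $i$ with $\Ext^{i}(M)\ne0$; it is infinite for $M=0$, and is unchanged by enlarging $E$. We use the following standard properties.
\begin{enumerate}
	\item[(C1)]
	If $M'\subset M$, then $\codim M$ is the minimum of $\codim M'$ and $\codim M/M'$. One has $\codim\Ext^{i}(M)\ge i$, with equality for $i=\codim M$.
	\item[(C2)]
	For an $\Omega$-module $M$, one has $\codim M=D-\dim\gr M$.
	\item[(C3)]
	If $M_{0}$ is a $\varpi$-torsion-free $\cO[[G]]$-module, then the codimension of $M_{0}[1/p]$ over $\Lambda$ equals that of $M_{0}/\varpi$ over $\Omega$.
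\end{enumerate}
The first follows from Auslander regularity \cite{venjakob}. The other two are instances of the invariance of grade on passing to a graded module (Theorem III.2.5.2 of \cite{zariskian}).

\subsection{The Lefschetz number of a module}

Let $\theta$ be an automorphism of $G$ with $\theta^{2}=1$. By a \emph{$\theta$-module} we mean a module with an involution, also written $\theta$, satisfying $\theta(\lambda x)=\theta(\lambda)\theta(x)$. For a $\theta$-module $M$ over $\Lambda$ we define
$$
	L(M)=\sum_{i}(-1)^{i}\tr\big(\theta\mid\Tor_{i}^{\Lambda}(E,M)\big)\in\Z.
$$
This is additive in short exact sequences.

\begin{theorem}
	\label{divisibility}
	Let $M$ be a $\theta$-module over $\Lambda$ of codimension at least $c$. Then
	$$
		L(M)\equiv0\bmod 2^{c},
		\qquad
		L(\Ext^{c}(M))\equiv L(M)\bmod 2^{c+1}.
	$$
\end{theorem}

\begin{proof}
Choose a $\theta$-stable finitely generated $\cO[[G]]$-submodule $M_{0}$ which spans $M$, and let $V=\gr(M_{0}/\varpi)$. By (C2) and (C3), this is a graded $S$-module of dimension at most $D-c$. Since $p$ is odd, we may choose the variables so that $\theta x_{i}=\epsilon_{i}x_{i}$ with $\epsilon_{i}=\pm1$. The degree and the eigenvalue of $\theta$ then give a grading of $S$ and of $V$ by $\Z\times\{\pm1\}$. Define
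$$
	P_{V}(t)
	=
	\prod_{i=1}^{D}(1-\epsilon_{i}t)\cdot\sum_{j}(\dim V_{j}^{+}-\dim V_{j}^{-})\,t^{j}.
$$

Take a finite free resolution of $V$ respecting this grading, and let $B_{i}$ be a homogeneous basis of its $i$-th term. If $\epsilon(b)$ denotes the eigenvalue of $\theta$ on $b$, then
$$
	P_{V}(t)=\sum_{i}(-1)^{i}\sum_{b\in B_{i}}\epsilon(b)\,t^{\deg b}.
$$
As $\Omega$ is complete, the resolution lifts to a free resolution of $M_{0}/\varpi$. As $M_{0}$ is $\varpi$-torsion-free, it lifts further to a free resolution of $M_{0}$. At each step eigenvectors can be lifted to eigenvectors, since $2$ is invertible. Hence $M$ has a $\theta$-equivariant free resolution whose bases have the same eigenvalues $\epsilon(b)$, and so
$$
	L(M)=P_{V}(1).
$$

We now calculate $P_{V}$ in a second way. Write $V$ as a quotient of a free module by a homogeneous submodule, and replace the submodule by its initial module for some monomial order. This changes none of the numbers $\dim V_{j}^{\pm}$, so it changes neither $P_{V}$ nor $\dim V$. The new module has a finite homogeneous filtration, whose quotients are shifts of modules $S/(x_{i}:i\in Z)$. Each set $Z$ which occurs has at least $c$ elements, and its contribution to $P_{V}$ is
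$$
	\pm t^{s}\prod_{i\in Z}(1-\epsilon_{i}t).
$$
At $t=1$ this is either $0$ or $\pm2^{|Z|}$. This proves the first congruence.

The dual of our resolution of $M$ has the same eigenvalues, so
$$
	L(M)=\sum_{i}(-1)^{i}L(\Ext^{i}(M)).
$$
The terms with $i<c$ vanish. Those with $i>c$ are divisible by $2^{c+1}$, by (C1) and the first congruence. The sign $(-1)^{c}$ has no effect on a multiple of $2^{c}$ modulo $2^{c+1}$.
\end{proof}

\begin{remark}
The exponent cannot be improved. If $\theta$ is inversion on $G=\Z_{p}^{c}$, then the trivial module has codimension $c$ and Lefschetz number $2^{c}$.
\end{remark}

\subsection{Codimension and growth}

The next lemma is of a familiar kind (compare \cite{ce-annals}). We write $G_{r}=G^{p^{r}}$.

\begin{lemma}
	\label{growthlemma}
	Let $C_{\bullet}$ be a bounded complex of finite free $\Omega$-modules, which is not exact, and let $c$ be the least codimension of its homology modules. Then
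	$$
		\dim_{k}H_{\bullet}\big(k[G/G_{r}]\otimes_{\Omega}C_{\bullet}\big)\asymp p^{r(D-c)}.
	$$
\end{lemma}

\begin{proof}
Put $q=p^{r}$. The kernel of $\Omega\to k[G/G_{r}]$ lies in $I^{q}$, and the graded ring of $k[G/G_{r}]$ is $S_{q}=S/(x_{1}^{q},\ldots,x_{D}^{q})$. Let $M$ be a non-zero $\Omega$-module with $\dim\gr M=\delta$. Then
$$
	\dim\Tor_{i}^{\Omega}(k[G/G_{r}],M)\le\dim\Tor_{i}^{S}(S_{q},\gr M)\ll q^{\delta}.
$$
For the last estimate, note that passing to an initial module can only increase the dimension of $\Tor$, and that the estimate is clear for the modules $S/(x_{i}:i\in Z)$. In the other direction, $k[G/G_{r}]\otimes_{\Omega}M$ surjects onto $M/I^{q}M$, which has dimension $\gg q^{\delta}$.

Now use the spectral sequence with terms $\Tor_{i}^{\Omega}(k[G/G_{r}],H_{j}(C_{\bullet}))$. The upper bound is immediate. For the lower bound, take the least $j$ with $\codim H_{j}(C_{\bullet})=c$. The term $(0,j)$ has dimension $\gg q^{D-c}$. No differential leaves it, and those which enter it come from terms of dimension $\ll q^{D-c-1}$.
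\end{proof}

\section{Relation to Congruence Subgroups}
\label{congruencesec}

We return to the notation of the introduction, with $E=\Q_{p}$. The group $G$ is uniform, and $\Gamma=\Gamma(Np)$ is a neat subgroup which is dense in $G$. Let $Y$ be the Borel--Serre compactification \cite{borel-serre} of the orientable manifold $\Gamma\backslash X$. Hill's description of Emerton's spaces by a local system \cite{hill} reads, in dual form,
$$
	\tH_{j}(N)=H_{j}(Y,\Lambda)=H_{j}(\Gamma,\Lambda),
	\qquad
	\tH_{j}^{\BM}(N)=H_{j}(Y,\partial Y,\Lambda).
$$
By transfer, $H_{j}(\Gamma,\Lambda)$ is a quotient of $H_{j}(\Gamma',\Lambda)$ whenever $\Gamma'$ has finite index in $\Gamma$. Hence $c(N')\le c(N)$ if $N$ divides $N'$.

\subsection{The boundary}

Let $\beta=(n-1)[F:\Q]$. This is the least dimension of the unipotent radical of a proper parabolic subgroup of $\bG$, and we have $l_{0}<\beta$.

\begin{lemma}
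	\label{boundary}
	The modules $H_{j}(\partial Y,\Omega)$ and $H_{j}(\partial Y,\Lambda)$ have codimension at least $\beta$.
\end{lemma}

\begin{proof}
The boundary has finitely many strata. The stratum of a parabolic subgroup with unipotent radical $U$ is a bundle over an arithmetic quotient, whose fibre is the nil-manifold with fundamental group $\Gamma\cap U$. The closure $G_{U}$ of $\Gamma\cap U$ in $G$ is its pro-$p$ completion. By \S4.2 of \cite{hill}, the homology of the fibre with coefficients in $\Omega$ is $\F_{p}[[G/G_{U}]]$, concentrated in degree $0$. The Borel--Moore homology of the stratum is therefore computed by a complex of finite sums of copies of this module, which has codimension $\dim U\ge\beta$. This gives the result over $\Omega$, by (C1). The result over $\Lambda$ follows from (C3), since $H_{j}(\partial Y,\Z_{p}[[G]])/p$ embeds in $H_{j}(\partial Y,\Omega)$.
\end{proof}

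\subsection{Duality}

Let $\theta$ be an involution of $\bG$ which is defined over $\Q$ and preserves $\Gamma$. Its Lefschetz number is
$$
	L(\theta,\Gamma)=\sum_{j}(-1)^{j}\tr(\theta\mid H_{j}(\Gamma,\Q)).
$$

\begin{proposition}
	\label{criterion}
	Let $c=c(N)$.
	\begin{enumerate}
		\item
		$L(\theta,\Gamma)$ is divisible by $2^{c}$.
		\item
		If $c<\beta$, then there is a degree $j\ge(d-c)/2$ in which both $\tH_{j}(N)$ and $\tH_{j}^{\BM}(N)$ have codimension $c$.
		\item
		If $c<\beta$ and $d-c$ is odd, then $L(\theta,\Gamma)$ is divisible by $2^{c+1}$.
	\end{enumerate}
\end{proposition}

\begin{proof}
We omit $N$ from the notation. The modules $\tH_{j}$ are $\theta$-modules. The spectral sequence $\Tor_{i}^{\Lambda}(\Q_{p},\tH_{j})\Rightarrow H_{i+j}(\Gamma,\Q_{p})$ gives
\begin{equation}
	\label{hochschild}
	L(\theta,\Gamma)=\sum_{j}(-1)^{j}L(\tH_{j}).
\end{equation}
Part (1) now follows from Theorem \ref{divisibility}.

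Assume that $c<\beta$. Poincar\'e duality gives a spectral sequence \cite{ce-survey}
$$
	\Ext^{i}(\tH_{j})\implies H^{i+j}(Y,\Lambda)=\tH^{\BM}_{d-i-j}.
$$
Its terms vanish for $i<c$, and have codimension greater than $c$ for $i>c$. Together with Lemma \ref{boundary}, this shows that both maps in
$$
	\tH_{d-c-j}\to\tH^{\BM}_{d-c-j}\to\Ext^{c}(\tH_{j})
$$
have kernel and cokernel of codimension greater than $c$. By (C1), the set of degrees in which the codimension equals $c$ is stable under $j\mapsto d-c-j$. This proves (2).

The two maps commute with $\theta$, up to the sign by which $\theta$ acts on the orientation. Theorem \ref{divisibility} therefore gives
$$
	L(\tH_{d-c-j})\equiv L(\tH_{j})\bmod 2^{c+1}.
$$
If $d-c$ is odd, then $j\mapsto d-c-j$ has no fixed point. The terms of (\ref{hochschild}) then fall into pairs, and each pair has sum divisible by $2^{c+1}$.
\end{proof}

\section{Calculation of some Lefschetz numbers}
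\label{levelonesec}

In this section $F=\Q$, $n\ge3$ and $N=1$. We put $m=\lfloor n/2\rfloor$. Let $J$ be the identity matrix if $n$ is odd, and the standard alternating matrix if $n$ is even. Define $\theta(g)=J\,{}^{t}g^{-1}J^{-1}$. The following calculation is by the method of Rohlfs \cite{rohlfs}; for the even case see also \cite{kionke-lefschetz}.

\begin{proposition}
	\label{zeta}
	For every odd prime $p$,
	$$
		L(\theta,\Gamma(p))=\pm\,p^{m^{2}}\prod_{i=1}^{m}(p^{2i}-1)\,\zeta(1-2i).
	$$
\end{proposition}

\begin{proof}
The Lefschetz number is the Euler characteristic of the fixed locus. The components of this locus correspond to the $\theta$-conjugacy classes of elements $b\in\Gamma(p)$ with $b\,\theta(b)=1$, and each component is a classifying space for the twisted centralizer of $b$.

Let $\mathcal{B}$ be the set of integral matrices which are symmetric of determinant $1$ (for $n$ odd), or alternating with the same Pfaffian as $J$ (for $n$ even). The map $b\mapsto bJ$ identifies the classes above with the orbits of $\Gamma(p)$ on $\{B\in\mathcal{B}:B\equiv J\bmod p\}$, for the action $B\mapsto gB\,{}^{t}g$. The reduction of $\mathcal{B}$ modulo $p$ is a single orbit of $\SL_{n}(\F_{p})$. Its stabilizer is $\mathrm{SO}_{2m+1}(\F_{p})$ or $\mathrm{Sp}_{2m}(\F_{p})$, and both groups have order $p^{m^{2}}\prod(p^{2i}-1)$. Hence
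$$
	L(\theta,\Gamma(p))
	=
	p^{m^{2}}\prod_{i=1}^{m}(p^{2i}-1)\cdot\sum_{B\in\SL_{n}(\Z)\backslash\mathcal{B}}\chi(\Gamma_{B}),
$$
where $\Gamma_{B}$ is the stabilizer of $B$ in $\SL_{n}(\Z)$ and $\chi$ is the orbifold Euler characteristic.

If $n$ is even, then there is one orbit, and $\chi(\mathrm{Sp}_{2m}(\Z))=\prod\zeta(1-2i)$ by Harder's theorem \cite{harder}.

If $n$ is odd, then the matrices of signature $(n-2j,2j)$ form one genus, for each $0\le j\le m$. Let $\epsilon_{j}$ be $1$ if $n-4j\equiv\pm1\bmod8$, and $-1$ otherwise. Siegel's mass formula, with the local factors given in \cite{conway-sloane} and the Gauss--Bonnet formula \cite{harder}, shows that the sum of the $\chi(\Gamma_{B})$ over this genus is
$$
	(-1)^{j}\binom{m}{j}\,(1+\epsilon_{j}2^{-m})\prod_{i=1}^{m}|\zeta(1-2i)|.
$$
Here $(-1)^{j}\binom{m}{j}$ comes from the real place, and $1+\epsilon_{j}2^{-m}$ from the prime $2$. (The case $j=0$ is the classical mass formula for the genus of $\Z^{n}$; for $j=m$ see also \cite{ratcliffe-tschantz}.) Since $\epsilon_{j}=(-1)^{j}\epsilon_{0}$, the sum over $j$ is $\epsilon_{0}\prod|\zeta(1-2i)|$.
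\end{proof}

We write $v_{2}$ for the $2$-adic valuation.

\begin{theorem}
	\label{levelone}
	Let $F=\Q$ and $n\ge3$. For every odd prime $p$,
	$$
		c(1)\le\lfloor n/2\rfloor\,\big(v_{2}(p^{2}-1)-2\big).
	$$
	If $p\equiv\pm3\bmod8$, then $c(1)\le l_{0}$.
\end{theorem}

\begin{proof}
We have $v_{2}(p^{2i}-1)=v_{2}(p^{2}-1)+v_{2}(i)$. By the theorem of von Staudt and Clausen, $v_{2}(\zeta(1-2i))=-2-v_{2}(i)$. Hence
$$
	v_{2}\big(L(\theta,\Gamma(p))\big)=m\,\big(v_{2}(p^{2}-1)-2\big),
$$
and the first assertion follows from Proposition \ref{criterion}(1).

If $p\equiv\pm3\bmod8$, then the valuation is $m$. For odd $n$ we have $l_{0}=m$, and we are done. For even $n$ we have $l_{0}=m-1$. In this case $m<\beta=2m-1$, and $d-m=2m^{2}-1$ is odd. Proposition \ref{criterion}(3) therefore excludes $c(1)=m$.
\end{proof}

\section{An Isolated Cusp Form}
\label{galoissec}

In this section $p>2n+3$ is unramified in $F$. Let $F_{0}$ be the maximal totally real subfield of $F$, and let $\sigma$ be the generator of $\Gal(F/F_{0})$, which may be trivial. We write $G_{L}$ for the absolute Galois group of a field $L$, and $\kappa$ for the $p$-adic cyclotomic character, which has Hodge--Tate weight $1$. Again $m=\lfloor n/2\rfloor$.

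\subsection{A residual representation}

Consider the elliptic curve
$$
	A:\ y^{2}+xy=x^{3}+a,
$$
which has $c_{4}=1$ and discriminant $\Delta=-a(1+432a)$. There are infinitely many multiples $a$ of $p$ for which $\Delta$ is square-free and prime to the discriminant of $F$. All but finitely many of these curves are modular over $F_{0}$, by Theorem 5 of \cite{fls}, and we fix one which is.

The curve $A$ is semi-stable, and has split multiplicative reduction at $p$. Since $p\ge11$, the Galois group of $\Q(A[p])$ is $\GL_{2}(\F_{p})$ (Theorem 4 of \cite{mazur}). No prime ramifies in both $\Q(A[p])$ and the Galois closure of $F$, so $G_{F}$ also surjects onto $\GL_{2}(\F_{p})$.

Let $\rho_{0}=\Sym^{n-1}T_{p}A$, viewed as a representation of $G_{F_{0}}$, and let $\bar\rho$ be its reduction. In the monomial basis, $\rho_{0}$ preserves an anti-diagonal bilinear form up to the multiplier $\kappa^{n-1}$. Let $H$ be the similitude group of this form, which is symplectic or orthogonal according as $n$ is even or odd. We write $\gh$ for the Lie algebra over $\F_{p}$ of the derived group of $H$, and $\gn\subset\gh$ for the strictly upper triangular matrices. The algebra $\gh$ has rank $m$, and as a representation of $\GL_{2}(\F_{p})$ it is a sum of distinct irreducibles:
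$$
	\gh=\bigoplus_{i=1,3,\ldots,2m-1}W_{i},
	\qquad
	W_{i}=\Sym^{2i}\otimes\det{}^{-i}.
$$
Let $\alpha$ be the simple root $\diag(z_{1},\ldots,z_{n})\mapsto z_{m}-z_{m+1}$. A non-zero vector in its root space $\gh_{\alpha}$ has Jordan type
$$
	\mu_{\alpha}
	=
	\begin{cases}
		(2,1,\ldots,1) & \hbox{if $n$ is even,}\\
		(3,1,\ldots,1) & \hbox{if $n$ is odd.}
	\end{cases}
$$

\begin{lemma}
	\label{functionals}
	The linear forms $u(Z)=Z_{m,m}-Z_{m+1,m+1}$ and $u^{*}(Z)=Z_{m+1,m}$ are both non-zero on every $W_{i}$.
\end{lemma}

\begin{proof}
After rescaling the basis, $\mathfrak{sl}_{2}$ acts through $e=\sum E_{j,j+1}$ and $f=\sum c_{j}E_{j+1,j}$, where $c_{j}=j(n-j)$. Let $z=\diag(z_{j})$ span the zero weight space of $W_{i}$. The relation $[e,[f,z]]=i(i+1)z$ says that
$$
	c_{j}(z_{j}-z_{j+1})-c_{j-1}(z_{j-1}-z_{j})=i(i+1)z_{j}.
$$
We also have $z_{n+1-j}=-z_{j}$. Thus $u(z)=0$ would give $z_{m}=z_{m+1}=0$, and the recurrence would give $z=0$. Hence $u(z)\ne0$, and $u^{*}([f,z])=c_{m}u(z)\ne0$.
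\end{proof}

\subsection{Local conditions}

We consider lifts of $\bar\rho$ to $H$ which agree with $\rho_{0}$ modulo the derived group. For the general formalism, see \S3 of \cite{patrikis}. Each condition below is stated up to conjugation, after a suitable choice of basis of $T_{p}A$. We check that it is formally smooth, and calculate its tangent space $L_{v}\subset H^{1}(F_{0,v},\gh)$. The symbol $h^{i}$ denotes the dimension of a local cohomology group.

\subsubsection{Primes above $p$}
We require the lift to be upper triangular, with diagonal $(\kappa^{n-1},\ldots,\kappa,1)$. These characters are distinct modulo $p$, so the flag is unique and this is a deformation condition.

The obstruction to lifting along a small extension lies in $H^{2}(\gn)$. The constituents of $[\gn,\gn]$ are of the form $\F_{p}(i)$ with $2\le i\le n-1$, so $H^{2}(\gn)=H^{2}(\gn/[\gn,\gn])=H^{2}(\F_{p}(1))^{m}$. The obstruction is therefore that of lifting $m$ classes with coefficients in $R(1)$, where $R$ is an Artinian ring. It vanishes by Kummer theory, and the condition is formally smooth.

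The space $L_{v}$ is the image of $H^{1}(\gn)$. We have $h^{0}(\gn)=0$ and $h^{2}(\gn)=h^{0}(\gh/\gn)=m$, so the local Euler characteristic formula gives
$$
	\dim L_{v}=h^{0}(\gh)+[F_{0,v}:\Q_{p}]\dim\gn.
$$

\subsubsection{The other primes of bad reduction}
Let $\Sigma$ be the set of primes of $F_{0}$ which divide $\Delta$ but not $p$. At such a prime, a generator of tame inertia maps under $\rho_{0}$ to a unipotent element which is regular modulo $p$. We require the lift to send this generator to a conjugate of that element. The centralizer of a regular unipotent element is smooth, and the possible images of Frobenius form a torsor under it. Hence the condition is formally smooth of relative dimension $\dim\gh$, and $\dim L_{v}=h^{0}(\gh)$. Any lift to the valuation ring of a finite extension of $\Q_{p}$ in which inertia acts unipotently satisfies this condition.

\subsubsection{Auxiliary primes}
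Let $v\nmid\Delta$ be unramified in $F$, and suppose that its arithmetic Frobenius acts on $A[p]$ as $\diag(t,1)$, where $t$ is a primitive root modulo $p$. We impose Ramakrishna's condition (see \S4 of \cite{patrikis}): Frobenius maps to an element of the diagonal torus on which $\alpha$ takes the value $\mathbf{N}v$, and inertia maps to the root group of $\alpha$. This is formally smooth, with
$$
	L_{v}=H^{1}_{\ur}(\ker\alpha)\oplus H^{1}(\gh_{\alpha}),
	\qquad
	\dim L_{v}=m=h^{0}(\gh).
$$
An unramified class $\phi\in H^{1}(\gh)$ lies in $L_{v}$ if and only if $u(\phi(\mathrm{Frob}_{v}))=0$. An unramified class $\psi\in H^{1}(\gh(1))$ is orthogonal to $L_{v}$ if and only if $u^{*}(\psi(\mathrm{Frob}_{v}))=0$.

\subsection{A unique lift}

\begin{proposition}
	\label{rigid}
	There is a finite set $Q$ of auxiliary primes with the following property. The deformations of $\bar\rho$ which satisfy the conditions above at $p$, $\Sigma$ and $Q$, and which are unramified elsewhere, have universal ring $\Z_{p}$.
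\end{proposition}

\begin{proof}
Complex conjugation fixes a subspace of dimension $i$ in $W_{i}$, and hence a subspace of dimension $\dim\gn$ in $\gh$. Neither $\gh$ nor $\gh(1)$ has global invariants. By the Greenberg--Wiles formula, the Selmer group and the dual Selmer group have the same dimension, whatever the set $Q$. If both vanish, then the universal ring is $\Z_{p}$, because the local conditions are formally smooth (\S3.2 of \cite{patrikis}). It is therefore enough to show that a non-zero Selmer group can be made smaller by adding one prime to $Q$.

Let $\phi$ and $\psi$ be non-zero classes in the Selmer group and the dual Selmer group, and let $L=F_{0}(A[p])$. We have $H^{1}(\SL_{2}(\F_{p}),\Sym^{k})=0$ for $k<p-3$, so $\phi$ and $\psi$ restrict to non-zero equivariant homomorphisms on $G_{L}$. Their images contain some $W_{i}$ and some $W_{i'}(1)$, respectively. The modules $\gh$ and $\gh(1)$ have no common constituent, as one sees from the centre of $\GL_{2}(\F_{p})$. Hence $(\phi,\psi)$ maps $G_{L}$ onto $\phi(G_{L})\times\psi(G_{L})$.

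Take an element of $G_{F_{0}}$ acting on $A[p]$ as $\diag(t,1)$. By Lemma \ref{functionals}, we can multiply it by an element of $G_{L}$ to obtain $\gamma$ with
$$
	u(\phi(\gamma))\ne0,
	\qquad
	u^{*}(\psi(\gamma))\ne0.
$$
Chebotarev's theorem now gives a new auxiliary prime $v$, at which $\phi\notin L_{v}$ and $\psi\notin L_{v}^{\perp}$.

First enlarge the local condition at $v$ from $H^{1}_{\ur}$ to $H^{1}_{\ur}+L_{v}$. This raises its dimension by one, and removes $\psi$ from the dual Selmer group. By the Greenberg--Wiles formula the Selmer group is unchanged. Shrinking the condition to $L_{v}$ then removes $\phi$.
\end{proof}

We fix such a set $Q$, and write $\rho:G_{F_{0}}\to H(\Z_{p})$ for the unique lift. Let $T=\Sigma\cup Q$. We put $\mu_{v}=(n)$ for $v\in\Sigma$, and $\mu_{v}=\mu_{\alpha}$ for $v\in Q$.

\subsection{Two lemmas at $p$}

The next two lemmas will show that the condition at $p$ can be detected by parity. We write $\St_{s}(\chi)$ for the Steinberg representation of $\GL_{s}$ twisted by a character $\chi$.

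\begin{lemma}
	\label{odddimension}
	Let $w$ be a prime of $F$ above $p$, and let $K(w)\subset\GL_{n}(F_{w})$ be the principal congruence subgroup of level $w$. Let $\pi_{w}$ be an irreducible generic self-dual representation such that $\dim\pi_{w}^{K(w)}$ is odd. Then
	$$
		\pi_{w}=\St_{n_{1}}(\chi_{1})\times\cdots\times\St_{n_{s}}(\chi_{s}),
		\qquad
		\chi_{i}^{2}=1.
	$$
\end{lemma}

\begin{proof}
Let $\F_{q}$ be the residue field. As $\pi_{w}$ is generic, it is a full induced representation $\delta_{1}\times\cdots\times\delta_{s}$, with $\delta_{i}$ an essentially square-integrable representation of $\GL_{n_{i}}(F_{w})$. Thus $\dim\pi_{w}^{K(w)}$ is the product of the corresponding dimensions for the $\delta_{i}$ and of the number of flags of type $(n_{1},\ldots,n_{s})$ over $\F_{q}$. All of these factors must be odd.

Suppose that the cuspidal support of $\delta_{i}$ consists of representations of $\GL_{f}$ with $f>1$. Then every constituent of its space of invariants has cuspidal support on a power of $\GL_{f}(\F_{q})$, with all factors isomorphic. By Green's formula \cite{green}, the degree of such a constituent is divisible by $\prod(q^{j}-1)$, where $j\le n_{i}$ and $f\nmid j$. This product is even. Hence $f=1$ and $\delta_{i}=\St_{n_{i}}(\chi_{i})$.

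Since $q$ is odd, the number of flags has the same parity as $n!/\prod n_{i}!$, which is even if two of the $n_{i}$ coincide. So the $n_{i}$ are distinct, and self-duality forces $\chi_{i}=\chi_{i}^{-1}$.
\end{proof}

\begin{lemma}
	\label{monodromy}
	Let $L/\Q_{p}$ be a finite extension with ramification index $e\le2$. Let $r:G_{L}\to\GL_{n}(\cO)$ be a lift of $\Sym^{n-1}A[p]$, which is semi-stable with Hodge--Tate weights in $[0,n-1]$. Then the monodromy operator $\sN$ on $D_{\mathrm{st}}(r)$ satisfies $\sN^{n-1}\ne0$.
\end{lemma}

\begin{proof}
We use two results of integral $p$-adic Hodge theory. Since $n-1\le p-2$, lattices in such representations correspond to strongly divisible modules \cite{liu}. Since $e(n-1)<p-1$, the torsion Breuil modules of weight at most $n-1$ form an abelian category, and the functor from this category to Galois representations is exact and fully faithful \cite{caruso}.

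Let $\cM$ and $\cM_{0}$ be the strongly divisible modules of $r$ and $\Sym^{n-1}T_{p}A$, taken covariantly. By these results, $\cM/\varpi$ is a direct sum of copies of $\cM_{0}/p$, compatibly with $\sN$. Setting the variable of Breuil's ring equal to zero turns $\cM$ and $\cM_{0}$ into $\sN$-stable lattices in the respective spaces $D_{\mathrm{st}}$. For the Tate curve $A$, the operator $\sN$ on this lattice is given by the valuation of the Tate parameter. This valuation is $e$, which is prime to $p$. As $(n-1)!$ is also prime to $p$, the operator $\sN^{n-1}$ is non-zero modulo $p$ on the lattice of $\cM_{0}$. It is therefore non-zero modulo $\varpi$ on the lattice of $\cM$.
\end{proof}

\subsection{The cusp form}

Fix an isomorphism $\bar\Q_{p}\cong\C$. Let $\Pi$ be the set of cuspidal representations $\pi$ of $\PGL_{n}(\A_{F})$ which are cohomological for the trivial coefficient system, and whose Galois representation $r_{\pi}$ \cite{hltt} has reduction $\bar\rho|_{G_{F}}$. We normalize $r_{\pi}$ to have determinant $\kappa^{n(n-1)/2}$. If $\pi^{\sigma}\cong\pi^{\vee}$, then $r_{\pi}$ is de Rham with Hodge--Tate weights $0,\ldots,n-1$, and local-global compatibility holds at every prime, including the monodromy operator \cite{caraiani1,caraiani2}.

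For a partition $\mu$ of $n$, we say that $\pi_{w}$ \emph{has type $\mu$} if it is of the form $\St_{\mu_{1}}(\chi_{1})\times\St_{\mu_{2}}(\chi_{2})\times\cdots$ with the $\chi_{i}$ unramified. As $p\nmid n$, we may identify $G$ with the principal congruence subgroup of level $p$ in $\PGL_{n}(F\otimes\Q_{p})$.

\begin{theorem}
	\label{isolated}
	There is exactly one $\pi\in\Pi$ with the following properties:
	\begin{enumerate}
		\item
		$\pi\cong\pi^{\vee}\cong\pi^{\sigma}$;
		\item
		$\pi$ is unramified away from $p$ and $T$, and has type $\mu_{v}$ at the primes above each $v\in T$;
		\item
		$\dim\pi_{p}^{G}$ is odd.
	\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Existence.}
By symmetric power functoriality for Hilbert modular forms \cite{newton-thorne}, $\rho_{0}$ comes from a cuspidal representation over $F_{0}$. This has weight zero and is Steinberg above $p$, so it is ordinary. We apply Theorem 2.4.1 of \cite{blggt}. It states that a polarized lift which is ordinary above $p$ is automorphic, provided that its reduction is ordinarily automorphic and is absolutely irreducible over $F_{0}(\zeta_{p})$, and that $p\ge2(n+1)$. Hence $\rho$ is automorphic. Let $\pi$ be the base change to $F$ \cite{arthur-clozel}. It is cuspidal because $\rho|_{G_{F}}$ is irreducible; it lies in $\Pi$, and it satisfies (1).

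At a prime of $\Sigma$ the monodromy of $\rho$ is regular. At $v\in Q$ it either has Jordan type $\mu_{\alpha}$ or is zero. If it were zero, then for $w\mid v$ the representation $\pi_{w}$ would be unramified, with two Satake parameters in ratio $\mathbf{N}w$; this is impossible for a generic representation. This proves (2).

Above $p$, the representation $\rho$ is upper triangular with diagonal $(\kappa^{n-1},\ldots,1)$, and so is semi-stable. By Lemma \ref{monodromy}, each $\pi_{w}$ with $w\mid p$ is an unramified twist of the Steinberg representation. Thus $\dim\pi_{p}^{G}$ is a power of $p$, which proves (3).

\emph{Uniqueness.}
Let $\pi\in\Pi$ satisfy (1), (2) and (3). Then $r_{\pi}$ has exactly one extension $r$ to $G_{F_{0}}$ with reduction $\bar\rho$. This uniqueness shows that $r\cong r^{\vee}\otimes\kappa^{n-1}$. Moreover $\det r=\det\rho_{0}$, since the two agree on $G_{F}$ and residually. As $\bar\rho$ is absolutely irreducible, we may take $r$ to be a lift of $\bar\rho$ to $H(\cO)$, for $E$ sufficiently large. We shall check the local conditions. Proposition \ref{rigid} then gives $r\cong\rho$, which determines $\pi$.

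Away from $p$ and $T$, the image of inertia is a pro-$p$ group of order at most $[F:F_{0}]$, so it is trivial. At the primes of $T$, inertia acts unipotently by (2). This settles the primes of $\Sigma$.

Let $v\in Q$. The eigenvalues of Frobenius are distinct modulo $\varpi$, so we may assume that Frobenius is diagonal. Since $t$ has order greater than $n$, the monodromy operator is of the form $\sum a_{j}E_{j,j+1}$. It preserves the bilinear form infinitesimally, so the set of $j$ with $a_{j}\ne0$ is stable under $j\mapsto n-j$. Its Jordan type is $\mu_{\alpha}$, so this set is $\{m\}$ for even $n$ and $\{m,m+1\}$ for odd $n$. The monodromy operator is thus a non-zero root vector for $\alpha$. It follows that $\alpha$ takes the value $\mathbf{N}v$ on Frobenius, as required.

Finally let $w\mid p$. By Lemma \ref{odddimension}, $r$ becomes semi-stable over $F_{w}(\sqrt{p})$. By Lemma \ref{monodromy}, we have $\pi_{w}=\St_{n}(\chi)$ with $\chi^{2}=1$. The slopes and the Hodge numbers of $D_{\mathrm{st}}(r\otimes\chi)$ are the same $n$ consecutive integers, and $\ker\sN^{i}$ carries the $i$ smallest slopes. Hence each $\ker\sN^{i}$ is weakly admissible, and $r|_{G_{F_{w}}}$ is upper triangular with diagonal $(\chi\kappa^{n-1},\ldots,\chi)$. Comparison with $\bar\rho$ shows that $\chi\equiv\kappa^{i}$ for some $0\le i\le n-1$. Since $\chi^{2}=1$ and $p-1>2(n-1)$, we have $\chi=1$. The flag is unique, so it is also stable under the decomposition group over $F_{0}$. The diagonal characters of that group are again powers of $\kappa$, since this holds both residually and on $G_{F_{w}}$.
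\end{proof}

\section{Non-vanishing Theorems}
\label{mainsec}

\begin{theorem}
	\label{largep}
	Let $F$ be totally real or CM, and let $p>2n+3$ be unramified in $F$. Then $c(N_{0})\le l_{0}$ for some integer $N_{0}$ prime to $p$.
\end{theorem}

\begin{proof}
We keep the notation of \S\ref{galoissec}, and divide the proof into four steps.

\emph{Step 1: some $\theta$-modules.}
Let $\theta(g)={}^{t}(g^{\sigma})^{-1}$. On $\PGL_{n}(F\otimes\R)$ this is a Cartan involution, and we let $K_{\infty}$ be the corresponding maximal compact subgroup, with all of its components. Let $K^{p}$ be the principal congruence subgroup of level $\prod_{v\in T}v$ in the finite adelic points of $\PGL_{n}/F$ away from $p$. The manifolds
$$
	Y_{r}=\PGL_{n}(F)\backslash\PGL_{n}(\A_{F})/K_{\infty}K^{p}G_{r}
$$
form a tower of coverings of $Y_{0}$ with group $G$. They carry actions of $\theta$ and of the finite group $\Phi=\prod_{w}\PGL_{n}(\cO_{F}/w)$, where $w$ runs over the primes above $T$.

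The constituents of the permutation representation of $\PGL_{n}(\F_{q})$ on full flags are indexed by partitions $\lambda$ of $n$. We label them $\tau_{\lambda}$, with $\tau_{(n)}$ the Steinberg representation. They are invariant under field automorphisms and under the inverse transpose. If $\pi_{w}$ has type $\mu$, then the multiplicity of $\tau_{\lambda}$ in $\pi_{w}^{K(w)}$ is the Kostka number $K_{\lambda\mu}$. For any other generic $\pi_{w}$ it is zero, since there is no Iwahori-fixed vector.

Given a family of partitions $\boldsymbol\lambda=(\lambda_{v})_{v\in T}$, let $\tau$ be the representation of $\Phi$ which is $\tau_{\lambda_{v}}$ at each prime above $v$. For $E$ large enough, it extends to $\Phi\rtimes\langle\theta\rangle$, and we fix an extension. Let $\gm$ be the maximal ideal attached to $\bar\rho|_{G_{F}}$ in the Hecke algebra over $\cO$ away from $p$ and $T$. It is stable under $\sigma$ and under duality, and hence under $\theta$. We obtain $\theta$-modules over $\Lambda$:
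$$
	M_{j}(\boldsymbol\lambda)
	=
	\Hom_{\Phi}\Big(\tau,\ \big(\varprojlim_{r}H_{j}(Y_{r},\cO)_{\gm}\big)[1/p]\Big).
$$
Localization at $\gm$ picks out a direct summand, compatibly with the Hochschild--Serre spectral sequence (see \S2.1 of \cite{gee-newton}). So, as in (\ref{hochschild}), the integer
$$
	L(\boldsymbol\lambda)=\sum_{j}(-1)^{j}L(M_{j}(\boldsymbol\lambda))
$$
is the Lefschetz number of $\theta$ on $\Hom_{\Phi}(\tau,H_{\bullet}(Y_{0},E)_{\gm})$. Up to sign, it may be calculated in cohomology.

\emph{Step 2: the contribution of a cusp form.}
By \cite{franke,franke-schwermer}, the cuspidal cohomology of $Y_{0}$ has a complement whose Hecke eigenvalues come from cusp forms on proper Levi subgroups. Up to twist these are regular algebraic, so by \cite{hltt} the associated Galois representations exist and are reducible. As $\bar\rho|_{G_{F}}$ is absolutely irreducible, the complement vanishes at $\gm$. By multiplicity one,
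$$
	H^{\bullet}(Y_{0},\C)_{\gm}
	=
	\bigoplus_{\pi\in\Pi}H^{\bullet}(\mathfrak{g},K_{\infty};\pi_{\infty})\otimes\pi_{f}^{K^{p}G}.
$$
Only those $\pi$ with $\pi^{\sigma}\cong\pi^{\vee}$ contribute to the trace. On such a $\pi$, the action of $\theta$ is a tensor product $\theta_{\infty}\otimes\theta_{f}$ of involutions.

Write $\mathfrak{g}=\mathfrak{k}\oplus\mathfrak{p}$ for the Cartan decomposition. By Lemme 3.14 of \cite{clozel} and \cite{vogan-zuckerman}, the space
$$
	H^{j}(\mathfrak{g},K_{\infty};\pi_{\infty})=\Hom_{K_{\infty}}(\wedge^{j}\mathfrak{p},\pi_{\infty})
$$
has dimension $\binom{l_{0}}{j-q_{0}}$, and its elements take values in the lowest $K_{\infty}$-type, which occurs once in $\pi_{\infty}$. (Here it is important that $K_{\infty}$ is the full maximal compact subgroup.) The involution $\theta_{\infty}$ commutes with $K_{\infty}$, so it acts on this $K_{\infty}$-type by a sign. Since $\theta$ acts on $\mathfrak{p}$ by $-1$, it acts on $H^{j}$ by this sign times $(-1)^{j}$. The alternating sum of the traces is therefore $\pm2^{l_{0}}$.

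The trace of an involution has the same parity as the dimension of the space on which it acts. We conclude that $2^{-l_{0}}L(\boldsymbol\lambda)$ is an integer, and that
\begin{equation}
	\label{parity}
	2^{-l_{0}}L(\boldsymbol\lambda)
	\equiv
	\sum_{\pi\in\Pi,\ \pi^{\sigma}\cong\pi^{\vee}}\dim\Hom_{\Phi}\big(\tau,\pi_{f}^{K^{p}G}\big)
	\mod 2.
\end{equation}

\emph{Step 3: counting modulo $2$.}
The map $\pi\mapsto\pi^{\sigma}$ permutes the terms of (\ref{parity}) and preserves their values. We may therefore restrict the sum to those $\pi$ with $\pi\cong\pi^{\vee}\cong\pi^{\sigma}$. Such a $\pi$ contributes nothing unless it is unramified away from $p$ and $T$, and has some type $\nu_{v}$ above each $v\in T$. In that case its contribution is congruent to
$$
	\dim\pi_{p}^{G}\cdot\prod_{v\in T}K_{\lambda_{v}\nu_{v}}.
$$
(If $v$ splits in $F$ then the Kostka number is squared, which does not alter its parity.)

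The Kostka matrix is unitriangular. Hence there are integers $a_{\boldsymbol\lambda}$ such that $\sum a_{\boldsymbol\lambda}\prod K_{\lambda_{v}\nu_{v}}$ equals $1$ if $\nu_{v}=\mu_{v}$ for all $v$, and equals $0$ otherwise. By Theorem \ref{isolated},
$$
	\sum_{\boldsymbol\lambda}a_{\boldsymbol\lambda}\,2^{-l_{0}}L(\boldsymbol\lambda)\equiv1\mod2.
$$
So some $L(\boldsymbol\lambda)$ is not divisible by $2^{l_{0}+1}$. By Theorem \ref{divisibility}, some $M_{j}(\boldsymbol\lambda)$ has codimension at most $l_{0}$. The same is then true of $(\varprojlim H_{j}(Y_{r},\cO))[1/p]$.

\emph{Step 4: return to $\SL_{n}$.}
The components of $Y_{0}$ are quotients $\Gamma_{i}\backslash X$, with $\Gamma_{i}=\PGL_{n}(F)\cap g_{i}K^{p}Gg_{i}^{-1}$. By weak approximation we may take each $g_{i}$ to be trivial at $p$. Then $\Gamma_{i}$ maps into $G$, and the module above is $\bigoplus H_{j}(\Gamma_{i},\Lambda)$. For a suitable $N_{0}$ prime to $p$, the group $\Gamma(N_{0}p)$ maps isomorphically onto a subgroup of finite index in every $\Gamma_{i}$. By transfer, each $H_{j}(\Gamma_{i},\Lambda)$ is a quotient of $\tH_{j}(N_{0})\otimes E$. Hence $c(N_{0})\le l_{0}$.
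\end{proof}

We can now prove the results announced in the introduction. The integer $N_{0}$ of case (B) is that of Theorem \ref{largep}.

\begin{theorem}
	\label{main}
	In each of the cases (A) and (B), there is a degree $j\ge q_{0}$ such that
	$$
		\codim\tH_{j}(N)=\codim\tH^{\BM}_{j}(N)\le l_{0}.
	$$
	In particular, $\cd(\bG,\Q_{p})\ge q_{0}$ and $\cd_{\cpct}(\bG,\Q_{p})\ge q_{0}$.
\end{theorem}

\begin{proof}
By Theorems \ref{levelone} and \ref{largep}, we have $c(N)\le l_{0}<\beta$. Proposition \ref{criterion}(2) provides a suitable degree $j\ge(d-c(N))/2\ge q_{0}$.
\end{proof}

\begin{corollary}
	\label{implication}
	In cases (A) and (B), if $\tH_{j}(N)$ and $\tH_{j}^{\BM}(N)$ vanish for $j>q_{0}$, then $\tH_{q_{0}}(N)$ has codimension exactly $l_{0}$.
\end{corollary}

\begin{proof}
The degree $j$ in the preceding proof satisfies $q_{0}\ge j\ge(d-c(N))/2\ge q_{0}$. Hence $j=q_{0}$ and $c(N)=l_{0}$.
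\end{proof}

\begin{corollary}
	\label{growth}
	In cases (A) and (B), the following hold as $r\to\infty$.
	\begin{enumerate}
		\item
		$\dim H^{\bullet}(\Gamma(Np^{r}),\F_{p})\gg p^{r(D-l_{0})}$.
		\item
		Let $W$ be an absolutely irreducible algebraic representation of $\bG$ over $E$, which is not isomorphic to its twist by $g\mapsto{}^{t}(g^{\sigma})^{-1}$. Let $W_{0}\subset W$ be a $G$-stable lattice. Then
		$$
			\dim_{k}H^{\bullet}(\Gamma(Np^{r}),W_{0})[\varpi]\gg p^{r(D-l_{0})}.
		$$
	\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{main} and (C3), some $H_{j}(Y,\Z_{p}[[G]])/p$ has codimension at most $l_{0}$ over $\Omega$. This module embeds in $H_{j}(Y,\Omega)$, so (1) follows from Lemma \ref{growthlemma}.

For large $r$, the group $\Gamma(Np^{r})$ acts trivially on $W_{0}/\varpi$. The universal coefficient sequence gives
$$
	\dim W\cdot\dim H^{\bullet}(\F_{p})=\dim H^{\bullet}(W)+2\dim H^{\bullet}(W_{0})[\varpi],
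$$
where the cohomology is that of $\Gamma(Np^{r})$. No unitary representation of $\bG(\R)$ has cohomology with coefficients in $W$ (Proposition II.6.12 of \cite{borel-wallach}). The interior cohomology therefore vanishes, and $H^{\bullet}(W)$ injects into the cohomology of the boundary. The dimension of the latter is at most $\dim W$ times the total mod $p$ Betti number of the boundary. By Lemmas \ref{growthlemma} and \ref{boundary}, this is $\ll p^{r(D-\beta)}$. Since $\beta>l_{0}$, part (2) follows from (1).
\end{proof}

\begin{remark}
For $\SL_{n}/\Q$, the primes not covered by Theorem \ref{main} are $p=2$ and those $p\equiv\pm1\bmod8$ with $p\le2n+3$. For the latter we have only the weaker bound of Theorem \ref{levelone}. The restriction on $F$ is more serious, since the method needs a Cartan involution which is defined over $\Q$.
\end{remark}

\end{document}
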